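\documentclass[a4paper,11pt]{article}
\usepackage[top=3cm,bottom=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,xspace,hyperref,times}
\hypersetup{colorlinks=true,linkcolor=black,citecolor=black,urlcolor=black}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{problem}{Problem}

\newcommand{\Res}{\ensuremath{{\sf Res}}\xspace}
\newcommand{\PHP}{\ensuremath{{\sf PHP}}\xspace}
\newcommand{\cl}{{\sf cl}}

\begin{document}

\title{{\bf \textsc{Exponential Res(2) Lower Bounds for the Weak Pigeonhole Principle}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $\Res(2)$, the extension of Resolution to 2-DNFs, needs exponentially many lines to prove the weak pigeonhole principle with any polynomial number of pigeons. For every constant $C>1$, a refutation of the statement that $n^C$ pigeons fit into $n$ holes has $2^{n^{\Omega(1/C)}}$ lines. The published lower bounds for $\Res(2)$ stop short of $n^2$ pigeons. Our bound remains exponential if each pigeon is confined to an arbitrary set of $n^{\Omega(1)}$ holes. The proof starts from the Resolution adversary of Khaniki, Pich and Sokolov, who protect an endangered pigeon by sending it to several holes at once. We give this protection to every wide line of the refutation, using two kinds of guards, each of which keeps the other one working.
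\end{abstract}

\section{Introduction}

The weak pigeonhole principle $\PHP^m_n$ says that $m\gg n$ pigeons do not fit into $n$ holes. It is the simplest form of approximate counting, and its proof complexity has been studied for four decades \cite{PWW,Rsur}. Its negation $\neg\PHP^m_n$ consists of the following clauses:
\begin{itemize}
\item[] (pigeon axioms) $\bigvee_{j\in[n]}x_{i,j}$, for $i\in[m]$;
\item[] (hole axioms) $\neg x_{i,j}\vee\neg x_{i',j}$, for $i\ne i'\in[m]$ and $j\in[n]$.
\end{itemize}

Haken \cite{Hak} proved an exponential Resolution lower bound for $m=n+1$, and Buss and Tur\'an \cite{BT} extended it to $m\le n^{2-\epsilon}$. At $m=n^2$ the method of random restrictions breaks down. A restriction can place at most $n$ pigeons, and that is too few to satisfy all wide clauses of a refutation. The obstacle was overcome by Raz \cite{Raz}, whose argument was simplified and strengthened by Razborov's method of pseudowidth \cite{R01,R03,R04}.

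For stronger systems the picture has been incomplete. The system $\Res(k)$, introduced by Kraj\'i\v{c}ek \cite{Kwphp}, operates with $k$-DNFs in place of clauses. When $k$ is polylogarithmic, the weak pigeonhole principle has quasipolynomial proofs \cite{PWW,MPW}. For small $k$, exponential lower bounds are known when $m$ is close to $n$ \cite{ABE,SBI,R15}. They all use random restrictions, and none of them reaches $m=n^2$, even for $k=2$. The case $k=2$ was singled out at the very beginning. Kraj\'i\v{c}ek \cite{Kwphp} showed that an exponential $\Res(2)$ lower bound for $\PHP^{n^4}_n$ would give a Resolution lower bound for Ramsey's theorem. The latter was eventually proved directly \cite{Pram}, without settling the question about $\Res(2)$.

\subsection{Our contribution}

We prove an exponential lower bound for every polynomial number of pigeons.

\begin{theorem}[Lower bound -- Informal, cf. Theorem \ref{t:main}]\label{t:inf}\ \newline
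There is $c>0$ such that for every $C>1$ and all sufficiently big $n$, each $\Res(2)$-refutation of $\neg\PHP^{m}_n$ with $m\le n^C$ has at least $2^{n^{c/C}}$ lines.
\end{theorem}

The formal version needs only that each pigeon axiom mentions many holes. It therefore covers the pigeonhole principle on every bipartite graph with polynomially many pigeons and left degree $n^{\Omega(1)}$. It also gives the bound $\exp\exp(\Omega(\log^{\delta}n))$ for $m=2^{\log^{2-\delta}n}$ pigeons, where $0<\delta<1$.
\medskip

Our starting point is the proof of the pseudowidth lower bound by Khaniki, Pich and Sokolov \cite[Section 3.2]{KPS}. Their adversary traces a Resolution refutation from the empty clause towards an axiom. Each pigeon has a random threshold, as in Razborov's work. When the current clause excludes nearly that many holes for a pigeon, the adversary sends the pigeon to several holes at once. This multi-matching satisfies the clauses which exclude substantially more holes, so the pigeon cannot be pushed further. A union bound over the clauses shows that only a few pigeons need this protection at any time.

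We extend the protection from pigeons to arbitrary lines. Each line that is wide in a suitable sense gets a {\em guard}, which is a short list of its terms. When too many terms on the list become impossible to satisfy, the guard is activated and the adversary makes almost all of the remaining ones true.

In $\Res(2)$ this is circular. Keeping a term $x\wedge y$ false costs nothing until $x$ is made true, and from then on it rules out $y$. So the variables made true for one guard can activate other guards. The union bound must now range over these variables too, and describing them takes more bits than it can afford. Our first step isolates conditions under which only a few of the true variables have to be described.

\begin{theorem}[From guards to adversaries -- Informal, cf. Theorem \ref{t:adv}]\ \newline
Suppose that for each line without a guard there are a few holes, and a set of variables rarely used by any guard, outside of which the conflicts between guards are sparse. Then there is an adversary whom the refutation does not catch.
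\end{theorem}

The second step shows that these conditions can always be met.

\begin{theorem}[Guards for short refutations -- Informal, cf. Theorem \ref{t:guards}]\ \newline
Every sufficiently short $\Res(2)$-refutation has guards as above.
\end{theorem}

View the positive terms of a line as a graph. We use two kinds of guards. {\em Dense} guards are sampled from large matchings. They tolerate atoms of low degree, but they need atoms of high degree to be rare. {\em Sparse} guards are sampled from large families of stars, and they make atoms of high degree rare. All sparse guards draw their variables from common sparse random pools. Inside these pools, a line without a large matching has few relevant variables, and we can describe them all. So the dense guards of one scale rely on the sparse guards of the same scale, and these rely on guards of the next scale.

With each new scale the number of variables involved grows by a factor $n^{\Omega(1)}$, while the number of holes shrinks only by a factor polylogarithmic in the length of the refutation. For $m=n^C$ the variables run out after $O(C)$ scales.

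\subsection{Related work}

\noindent {\em Resolution.} The bound of Razborov \cite{R03,R04} is $\exp(\Omega(n/\log^2m))$, and Buss and Pitassi \cite{BP} gave refutations of size $2^{O(\sqrt{n\log n})}$ for large $m$. De Rezende, Nordstr\"om, Risse and Sokolov \cite{dRNRS} extended pseudowidth to sparse expanders. Our geometrically distributed thresholds come from Razborov's pigeon filter lemma. The greedy arguments in Lemmas \ref{l:greedy} and \ref{l:cover} are relatives of the closure operation on expanders \cite{AR,dRNRS}. Tracing a proof with an adversary goes back to Pudl\'ak and Buss \cite{PB}.
\smallskip

\noindent {\em $\Res(k)$.} Atserias, Bonet and Esteban \cite{ABE} proved an exponential $\Res(2)$ lower bound for $m=cn$. For $m=2n$, Segerlind, Buss and Impagliazzo \cite{SBI} handled $k\le\sqrt{\log n/\log\log n}$, and Razborov \cite{R15} handled $k\le\epsilon\log n/\log\log n$. The dichotomy between a large matching and a small cover, which we refine in Section \ref{s:patterns}, is the basis of these works. The short description of the adversary's state in Lemma \ref{l:few} resembles the fingerprints of Kleitman and Winston \cite{KW}.
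\smallskip

\noindent {\em Other encodings.} With many pigeons, lower bounds beyond Resolution are known for related formulas in which a restriction can act on every pigeon without filling up the holes. Examples are the binary encoding in $\Res(k)$ \cite{DGGM} and the weak rank principle in Polynomial Calculus Resolution \cite{GGRT}.
\smallskip

\noindent {\em Algebraic methods.} Braun \cite{Bra} recently proved an exponential lower bound for the binary pigeonhole principle with $n+1$ pigeons in Resolution over parities. Pang \cite{Pang} turned the method into a general relation between degree and size, which also applies to $\Res(k)$. Like the width-size relation \cite{BW}, it deteriorates with the number of variables, and it gives nothing for $\PHP^{n^2}_n$.

\subsection{Open problems}

\noindent {\bf Wider terms.} Our proof does not extend to $\Res(3)$. Making one variable true turns a 3-DNF into a 2-DNF, which needs its own cover. The covers belonging to different true variables add up, and we do not know how to keep their union rare.

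\begin{problem} Does $\neg\PHP^{n^2}_n$ require exponential $\Res(3)$-refutations?
\end{problem}

\noindent {\bf More pigeons.} Theorem \ref{t:main} stops being superpolynomial in the size of the formula when $\log m$ reaches about $\log^2n/\log\log n$, because every scale costs a multiplicative factor in the number of holes.

\begin{problem} Does $\neg\PHP^m_n$ require $\Res(2)$-refutations of size $2^{n^{\Omega(1)}}$ for all $m$?
\end{problem}

\noindent {\bf Other variants.} We rely on sending one pigeon to many holes and on leaving holes empty, so the functional and onto versions are not covered. Also, our adversary is built from the given refutation, and we do not claim that it is efficient in the sense of \cite{KPS}.

\section{From guards to adversaries}\label{s:adv}

In this section we define guards and show that a refutation cannot have them. Logarithms are to base 2.
\medskip

\noindent {\bf Multi-matchings.} An {\em atom} is a pair $e=(i,j)\in[m]\times[n]$. We say that $e$ {\em lies in} hole $j$ and write $x_e$ for $x_{i,j}$. Let $N:=mn$. A {\em multi-matching} is a set of atoms with at most one atom in each hole. We identify it with the assignment that makes exactly its atoms true. The multi-matchings are the assignments satisfying the hole axioms.
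\medskip

\noindent {\bf The system $\Res(2)$.} A line is a 2-DNF, viewed as a set of terms. An initial line is a clause of the refuted formula or a tautology, and the last line is empty. The rules are weakening, AND-introduction, AND-elimination and cut \cite{Kwphp,SBI}. We use only two of their properties: every inference is sound, and every premise has at most two terms which do not occur in the conclusion.

From now on, $\Phi$ is a set of clauses without negative literals, and $\pi$ is a $\Res(2)$-refutation with $L$ lines of $\Phi$ together with the hole axioms. We normalize $\pi$ as follows. Terms $x_e\wedge\neg x_e$ are deleted. For $e\ne e'$ in the same hole, terms $x_e\wedge x_{e'}$ are deleted and terms $x_e\wedge\neg x_{e'}$ are replaced by $x_e$. This does not change the value of any line on any multi-matching. So the inferences remain sound on multi-matchings, and the second property is preserved.

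\begin{definition}[Guard system]\label{d:guard}
A {\em $(\kappa,w)$-guard system} for $\pi$ consists of the following data.
\begin{itemize}
\item[$\circ$] A set of holes, called {\em empty}.
\item[$\circ$] A partition of the lines into {\em wide}, {\em trivial} and {\em narrow} ones. The clauses of $\Phi$ are wide. A trivial line is true on every multi-matching that has no atom in an empty hole.
\item[$\circ$] For each wide line $F$, a list of $\kappa^{23}$ {\em options}, called the {\em guard} $F$. An option is a nonempty set of atoms outside the empty holes. It is the set of positively occurring atoms of a term of $F$ whose negated atom, if there is one, lies in an empty hole.
\item[$\circ$] For each narrow line $D$, a set of atoms $X_D$ and a set $B_D$ of at most $w/\kappa^5$ holes. The last line is narrow and its set $B_D$ is empty.
\end{itemize}
For a narrow line $D$, call an atom {\em regular} if it occurs in some option, is not in $X_D$, and does not lie in a hole of $B_D$. Two distinct regular atoms {\em conflict} if they lie in the same hole or their conjunction is a term of $D$. An option is {\em live} unless it consists of two atoms whose conjunction is a term of $D$. Let $A_D(F)$ be the set of regular atoms in the live options of the guard $F$. For every narrow $D$ we require:
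\begin{itemize}
\item[{\rm(G1)}] Every term of $D$ with two negative literals mentions a hole of $B_D$. If $x_e\wedge\neg x_{e'}$ is a term of $D$ and $e$ is regular, then $e'$ lies in a hole of $B_D$.
\item[{\rm(G2)}] For every guard $F$, each hole meets at most $\kappa$ options of $F$, the set $X_D$ meets at most $\kappa$ options of $F$, and each regular atom conflicts with at most $\kappa$ atoms of $A_D(F)$.
\item[{\rm(G3)}] For every set $U$ of at most $2w$ guards, there are at most $\kappa|U|$ pairwise disjoint conflicting pairs inside $\bigcup_{F\in U}A_D(F)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{t:adv}\ \newline
There is $\kappa_0$ such that the following holds. If $\kappa\ge\max\{\kappa_0,10\log(LN)\}$, $\kappa^{10}\le w\le N$ and $\kappa^2$ divides $w$, then $\pi$ has no $(\kappa,w)$-guard system.
\end{theorem}

In the rest of the section we fix such a guard system and derive a contradiction.
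\medskip

\noindent {\bf Positions.} A {\em position} is a triple $(D,D^+,B)$, where $D$ is a narrow line and one of the following holds.
\begin{itemize}
\item[$\circ$] $D^+=D$ and $B=B_D$.
\item[$\circ$] $D^+=D\cup D'$ for a premise $D'$ of $D$. The set $B$ consists of $B_D$, the at most four holes mentioned in $D'\setminus D$ and, if $D'$ is narrow, an initial segment of $B_{D'}$.
\end{itemize}
There are at most $2^{\kappa}$ positions, and $|B|\le3w/\kappa^5$. The holes in $B$ are called {\em frozen}.

In a position, atoms in frozen holes no longer count as regular. We write $A(F)$ for what remains of $A_D(F)$, and $A(U):=\bigcup_{F\in U}A(F)$. Conditions (G2) and (G3) remain true. So does (G1) for $D^+$ and $B$, because the terms of $D^+\setminus D$ mention only frozen holes.

A {\em filling} $\beta$ is a multi-matching all of whose atoms lie in frozen holes that are not empty. Given a position and a filling, we make four definitions.
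\begin{itemize}
\item[$\circ$] An atom is {\em banned} if it lies in an empty or frozen hole and is not in $\beta$.
\item[$\circ$] A multi-matching is {\em valid} if it contains $\beta$, contains no banned atom, and falsifies $D^+$.
\item[$\circ$] The {\em closure} $\cl(\gamma)$ of a set of atoms $\gamma$ is the least superset of $\beta\cup\gamma$ with the following property. Suppose a term of $D^+$ contains $\neg x_e$, and its other literal, if any, is $x_{e'}$ with $e'\in\cl(\gamma)$ or $\neg x_{e'}$ with $e'$ banned. Then $e\in\cl(\gamma)$.
\item[$\circ$] An option $o$ is {\em blocked by} $\gamma$ if $o$ contains a banned atom, or $o\cup\gamma$ has two atoms in one hole, or some term of $D^+$ has all its positive atoms in $o\cup\gamma$ and all its negated atoms banned.
\end{itemize}
Both closure and blocking are monotone in $\gamma$. An option which is not live is always blocked. An option contained in a valid multi-matching is not blocked by it.

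\begin{lemma}\label{l:basic} Let $\alpha$ be valid and $\gamma,\nu\subseteq\alpha$, where $\nu$ consists of regular atoms.
\begin{itemize}
\item[1.] $\cl(\gamma)$ is a valid subset of $\alpha$, and $\cl(\gamma\cup\nu)=\cl(\gamma)\cup\nu$.
\item[2.] If an option of a guard $F$ is blocked by $\gamma\cup\nu$ but not by $\gamma$, then it is live, and it meets $X_D$ or contains an atom of $A(F)$ which conflicts with an atom of $\nu$.
\end{itemize}
\end{lemma}

\proof Since $\alpha$ falsifies $D^+$, it has the property defining the closure, so $\cl(\gamma)\subseteq\alpha$. Consider a term of $D^+$. If it has no negative literal, it is false on $\alpha$ and hence on $\cl(\gamma)$. If it has exactly one, it is false on $\cl(\gamma)$ by the definition of the closure. If it has two, then by (G1) one of its atoms lies in a frozen hole. That atom is in $\beta$, or it is banned and the other atom is in $\cl(\gamma)$. So $\cl(\gamma)$ is valid. If $e\in\nu$ and $x_e\wedge\neg x_{e'}$ is a term of $D^+$, then $e'\in\alpha$ and $e'$ lies in a frozen hole, so $e'\in\beta$. Thus $\nu$ forces no new atoms, which proves Item 1.

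For Item 2, the option $o$ is live and has no banned atom, as it is not blocked by $\gamma$. The reason why it is blocked by $\gamma\cup\nu$ involves an atom $a\in\nu$. Since $\alpha$ is valid, it also involves an atom $b\in o\setminus\alpha$. So $a$ and $b$ share a hole or form a term of $D^+$, and in the latter case the term is in $D$ because $a$ is regular. The atom $b$ is neither banned nor in $\beta$, so its hole is not frozen. Hence $b\in X_D$, or $b\in A(F)$ and $b$ conflicts with $a$. \qed
\medskip

\noindent {\bf Resolving conflicts.} The next two lemmas concern a fixed position. They use only (G2) and (G3).

\begin{lemma}\label{l:greedy} Let $U$ be a set of at most $w$ guards, $\nu\subseteq A(U)$, and $k>2\kappa$ an integer. There are a set $V$ of at most $2\kappa|U|/k$ guards and a matching $M$ of at most $2\kappa|U|$ conflicting pairs, each joining an atom of $\nu$ to an atom of $A(V)$, with the following property. For every guard $F$, at most $4k\kappa$ unmatched atoms of $A(F)$ conflict with an unmatched atom of $\nu$.
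\end{lemma}

\proof Start with $V=M=\emptyset$. As long as some guard $F$ admits $k$ disjoint conflicting pairs of unmatched atoms, each joining $\nu$ to $A(F)$, add these pairs to $M$ and add $F$ to $V$. After $t\le|U|$ steps, (G3) gives $tk=|M|\le2\kappa|U|$. As $k>2\kappa$, the process stops within $2\kappa|U|/k$ steps.

At the end, fix $F$ and take a maximal family of disjoint conflicting pairs of unmatched atoms joining $\nu$ to $A(F)$. It has fewer than $2k$ endpoints. Each atom we have to count is one of these endpoints or conflicts with one. By (G2) there are at most $2k(1+\kappa)\le4k\kappa$ such atoms. \qed

\begin{lemma}\label{l:cover} For every set $U$ of at most $w$ guards there is a set $Z(U)$ of regular atoms such that, for every guard $F$,
\begin{itemize}
\item[1.] if $a\in A(U)$ conflicts with $b\in A(F)$, then $a\in Z(U)$ or $b\in Z(U)$;
\item[2.] $|Z(U)\cap A(F)|\le\kappa^4$.
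\end{itemize}
\end{lemma}

\proof We use recursion on $|U|$, starting with $Z(\emptyset):=\emptyset$. Apply Lemma \ref{l:greedy} with $\nu=A(U)$ and $k=4\kappa$. Let $Z_1$ be the set of matched atoms, so $|Z_1|\le4\kappa|U|$. Let $Z_2$ be the set of unmatched atoms of all the sets $A(F)$ which conflict with an unmatched atom of $A(U)$. Then $Z_1\cup Z_2$ satisfies Item 1, and $|Z_2\cap A(F)|\le16\kappa^2$ for all $F$.

Starting from $U'=\emptyset$, add to $U'$ any guard $F$ such that $A(F)$ has at least $8\kappa$ atoms in $Z_1\setminus A(U')$, as long as there is one. Then $|U'|\le|U|/2$. Put
$$Z(U):=Z(U')\cup(Z_1\setminus A(U'))\cup Z_2.$$
Item 1 holds because $Z(U')$ takes care of the pairs with an atom in $A(U')$. Each of the at most $\log w+1\le\kappa$ levels of the recursion contributes at most $16\kappa^2+8\kappa$ atoms to $A(F)$. This gives Item 2. \qed
\medskip

We fix one such set $Z(U)$ for every position and every $U$. By (G2), at most $2\kappa^5$ options of any guard meet $X_D$ or are live and meet $Z(U)$.
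\medskip

\noindent {\bf Plans and thresholds.} The adversary now makes its random choices, once and for all. Put
$$\Delta:=\kappa^{12},\qquad f:=w/\kappa^2.$$
Each option of each guard $F$ is put in the {\em plan} of $F$ independently with probability $\kappa^{-9}$. Independently, $F$ gets a random integer $Y_F$ with $\Pr[Y_F\ge y]=2^{-y}$ for $y=0,1,\dots$, and the {\em threshold}
$$\theta_F:=(2\kappa-Y_F)\Delta.$$
The {\em load} $\lambda_F(\gamma)$ is the number of options in the plan of $F$ which are blocked by $\cl(\gamma)$.

To state what we need from these choices, we define a search procedure. A {\em seed} consists of a position, a filling, a set $V$ of at most $2w/\kappa^8$ guards and a set $\gamma_0$ of at most $2w/\kappa^4$ atoms. There are at most $2^f$ seeds. Given a seed, call an option {\em marked} if it meets $X_D$, or is live and meets $Z(V)$. Let $\lambda'_F(\gamma)$ be the number of unmarked options in the plan of $F$ which are blocked by $\cl(\gamma)$.

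The {\em search} takes a seed and a string of $f$ bits, and starts with $\gamma=\gamma_0$. In each step it {\em visits} the first guard $F$, in a fixed order, which has not been visited yet and satisfies $\lambda'_F(\gamma)\ge\theta_F-\Delta$. For each marked option in the plan of $F$ it reads the next bit, and it adds the atoms of the option to $\gamma$ if the bit is 1. The search stops when there is no guard to visit, when it has visited $w$ guards, or when it needs a bit and has none left.

\begin{lemma}\label{l:random} The plans and thresholds can be chosen so that the following holds.
\begin{itemize}
\item[1.] For every guard $F$ we have $\theta_F>0$, and the plan of $F$ has more than $\theta_F+\Delta$ options.
\item[2.] The search never runs out of bits.
\item[3.] For every seed and every set $\gamma$ of at most $3f$ atoms, if at least $w$ guards satisfy $\lambda'_F(\gamma)\ge\theta_F-\Delta$, then some guard satisfies $\lambda'_F(\gamma)\ge\theta_F+\Delta$.
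\end{itemize}
\end{lemma}

\proof We show that each item fails with probability tending to 0 as $\kappa\to\infty$. There are at most $L\le2^{\kappa}$ guards. So with high probability all $Y_F$ are less than $2\kappa$, and by Chernoff's bound all plans have at least $\kappa^{14}/2$ options. This gives Item 1.

For Item 2, fix a seed, a string, the thresholds, and the choices for all unmarked options. Which options are marked depends only on the seed. The search learns whether a marked option is in a plan only when it visits its guard. It inspects at most $2w\kappa^5$ marked options, and each is in the plan with probability $\kappa^{-9}$, independently of the past. So it needs more than $f$ bits with probability at most
$$\binom{2w\kappa^5}{f}\kappa^{-9f}\le\left(\frac{2e}{\kappa^2}\right)^f.$$
There are at most $4^f$ pairs of a seed and a string.

For Item 3, fix the plans, a seed and $\gamma$. This determines the numbers $\lambda'_F(\gamma)$. The two inequalities read $Y_F\ge y_F$ and $Y_F\ge y_F+2$, for some fixed $y_F$. Condition on the set of guards satisfying the first one. Each of them then satisfies the second one independently with probability at least $1/4$. So the item fails for this seed and $\gamma$ with probability at most $(3/4)^w$. There are at most $2^{4f\kappa}=2^{4w/\kappa}$ pairs of a seed and a set $\gamma$. \qed
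\medskip

\noindent {\bf States.} Fix plans and thresholds as in Lemma \ref{l:random}. A {\em state} of the adversary consists of a position, a filling, and a sequence of distinct {\em active} guards $F_1,\dots,F_t$ with $t\le w$. Each active guard {\em holds} some of the options in its plan. Let $\eta_i$ be the union of the options held by $F_1,\dots,F_i$, and let $\alpha:=\cl(\eta_t)$. We require:
\begin{itemize}
\item[(S1)] $\alpha$ is valid;
\item[(S2)] $\lambda_{F_i}(\eta_{i-1})\ge\theta_{F_i}$ for every $i\in[t]$;
\item[(S3)] each active guard $F$ holds all but at most $\theta_F+\Delta/2$ options of its plan;
\item[(S4)] each inactive guard $F$ satisfies $\lambda_F(\eta_t)<\theta_F+\Delta/4$.
\end{itemize}
The state is {\em stable} if $\lambda_F(\eta_t)<\theta_F$ for every inactive $F$. Held options are not blocked by $\alpha$. Hence in every state,
\begin{equation}\label{e:safe}\lambda_F(\eta_t)<\theta_F+\Delta\quad\text{for every guard }F.\end{equation}

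The next lemma takes the place of the union bound over clauses in the pseudowidth method.

\begin{lemma}\label{l:few} In every state, fewer than $w$ guards are active or satisfy $\lambda_F(\eta_t)\ge\theta_F$.
\end{lemma}

\proof We first construct a seed. Let $\nu$ be the set of regular atoms in $\eta_t$. Held options are live, so $\nu\subseteq A(\{F_1,\dots,F_t\})$. Apply Lemma \ref{l:greedy} with $k=\kappa^9$ to get $V$ and $M$, where $|V|\le2w/\kappa^8$. Let $\gamma_0$ be the set of matched atoms of $\nu$ outside $Z(V)$. No two atoms of $\nu$ conflict, so the partner of an atom of $\gamma_0$ is in $A(V)$. By Lemma \ref{l:cover} this partner is in $Z(V)$. Therefore $|\gamma_0|\le\kappa^4|V|\le2w/\kappa^4$. The current position and filling, together with $V$ and $\gamma_0$, form a seed.

Run the search on this seed, answering 1 exactly for the options held by the visited guard. It does not run out of bits. Its final set $\gamma$ is contained in $\alpha$ and has at most $3f$ atoms.

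Suppose the search visited $w$ guards. By monotonicity they all satisfy $\lambda'_F(\gamma)\ge\theta_F-\Delta$. By Item 3 of Lemma \ref{l:random}, some guard then has $\lambda_F(\eta_t)\ge\lambda'_F(\gamma)\ge\theta_F+\Delta$, contradicting (\ref{e:safe}). So the search visited fewer than $w$ guards, and they include every $F$ with $\lambda'_F(\gamma)\ge\theta_F-\Delta$.

We claim that if $F_1,\dots,F_i$ were all visited, then
\begin{equation}\label{e:approx}\lambda_F(\eta_i)\le\lambda'_F(\gamma)+\Delta\quad\text{for every guard }F.\end{equation}
Let $\nu'$ be the set of unmatched atoms of $\nu\setminus Z(V)$. An atom of a marked option held by one of $F_1,\dots,F_i$ is in $\gamma$. An atom of an unmarked held option is in $\beta$ or in $\nu\setminus Z(V)$, and in the latter case it is in $\gamma_0$ or in $\nu'$. By Lemma \ref{l:basic}, $\cl(\eta_i)\subseteq\cl(\gamma)\cup\nu'$.

Consider an unmarked option of $F$ which is blocked by $\cl(\gamma)\cup\nu'$ but not by $\cl(\gamma)$. By Lemma \ref{l:basic} it contains an atom $b\in A(F)$ which conflicts with some $a\in\nu'$. Neither $a$ nor $b$ is in $Z(V)$, so $b\notin A(V)$ by Lemma \ref{l:cover}. Also $b\notin\nu$, so $b$ is unmatched. By Lemma \ref{l:greedy} there are at most $4\kappa^{10}$ such atoms $b$, and by (G2) they lie in at most $4\kappa^{11}$ options. Adding the at most $2\kappa^5$ marked options gives (\ref{e:approx}).

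By (S2), (\ref{e:approx}) and induction on $i$, all active guards were visited. By (\ref{e:approx}) with $i=t$, so was every guard with $\lambda_F(\eta_t)\ge\theta_F$. \qed

\begin{lemma}\label{l:stable} Every state can be extended, by activating more guards, to a stable state with the same position and filling.
\end{lemma}

\proof Let $U$ be the set of inactive guards with $\lambda_F(\eta_t)\ge\theta_F$, and suppose $U\ne\emptyset$. By Lemma \ref{l:few}, $t+|U|<w$. Append the guards of $U$ to the sequence. Each of them holds all options in its plan which are not blocked by $\alpha$ and are disjoint from $X_D\cup Z(U)$. Condition (S2) holds by monotonicity. Condition (S3) follows from (S4) and $2\kappa^5<\Delta/4$.

Let $\nu$ be the set of atoms of the newly held options that are not in $\alpha$. These atoms are not banned and not in $\beta$, so $\nu\subseteq A(U)\setminus Z(U)$. We check that $\alpha\cup\nu$ is valid.
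\begin{itemize}
\item[$\circ$] Two atoms of $\nu$ do not share a hole or form a term, by Lemma \ref{l:cover}.
\item[$\circ$] An atom of $\nu$ does not form a term on its own, and it does not share a hole or form a term with an atom of $\alpha$, because its option is not blocked.
\item[$\circ$] If $e\in\nu$ and $x_e\wedge\neg x_{e'}$ is a term, then $e'$ lies in a frozen hole by (G1). It is not banned, because the option of $e$ is not blocked. So $e'\in\beta$ and the term is false.
\end{itemize}
Every other term is false on $\alpha\cup\nu$ because it is false on $\alpha$. By Lemma \ref{l:basic} the new closure is $\alpha\cup\nu$, so (S1) holds.

By Lemmas \ref{l:basic} and \ref{l:cover}, a newly blocked option meets $X_D$, or is live and meets $Z(U)$. So no load grows by more than $2\kappa^5$, and (S4) holds. We have obtained a state with more active guards, and we repeat this until the state is stable. \qed
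\medskip

\noindent {\bf Tracing the refutation.} At the last line of $\pi$, the empty filling and the empty sequence of guards form a stable state, since no option is blocked. Suppose the adversary has a stable state at a position $(D,D,B_D)$. Then $D$ is false on the multi-matching $\alpha$, so it is not a hole axiom or a tautology. It is not in $\Phi$, since it is narrow. Therefore $D$ is derived by an inference, and some premise $D'$ is false on $\alpha$. The line $D'$ is not trivial. We show that $D'$ is narrow and that there is a stable state at $(D',D',B_{D'})$. This cannot go on forever, so Theorem \ref{t:adv} follows.
\smallskip

\noindent {\em Freezing.} Suppose that, in a stable state, we freeze at most four more holes and add to $D^+$ some terms which are false on $\alpha$ and mention only frozen holes. Let the new filling consist of the atoms of $\alpha$ in the frozen holes. Then $\alpha$ is still valid. Closures can only grow and they stay inside $\alpha$, so $\cl(\eta_t)$ is still $\alpha$. Blocked options remain blocked. Hence (S1)--(S3) are preserved.

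Consider a newly blocked option $o$ which meets none of the newly frozen holes. It is blocked by a term, and since $\alpha$ is valid this term has a positive atom $e\in o\setminus\alpha$. The hole of $e$ is not frozen, so the term belongs to $D$. As $o$ was not blocked before, the term has a negated atom that was not banned before and so lies outside the holes of $B_D$. By (G1), $e\in X_D$. By (G2), no load has grown by more than $5\kappa$. So (S4) holds and we again have a state.
\smallskip

\noindent {\em Moving to the premise.} First add the terms of $D'\setminus D$ and freeze their holes, in one such step. If $D'$ were wide, all options of its guard would now be blocked. This contradicts (\ref{e:safe}) and Item 1 of Lemma \ref{l:random}. So $D'$ is narrow. Stabilize the state using Lemma \ref{l:stable}. Then freeze the holes of $B_{D'}$ one at a time, stabilizing after each. The result is a stable state in which $D'\subseteq D^+$ and $B_{D'}\subseteq B$.
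\smallskip

\noindent {\em Forgetting.} Pass to the position $(D',D',B_{D'})$, with the filling given by the atoms of $\alpha$ in the holes of $B_{D'}$. The set $\alpha$ is valid here too. For $\gamma\subseteq\eta_t$, the new value of $\lambda_F(\gamma)$ is at most the old value of $\lambda_F(\eta_t)$.

Build a new sequence of active guards, starting from the empty one. Whenever a formerly active guard, not yet taken, has load at least its threshold with respect to the options held by the guards already taken, append it with the options it held before. When this stops, (S1) holds by Lemma \ref{l:basic}, (S2) holds by construction, and (S3) is inherited. Every guard that was not taken has load below its threshold. So the new state is stable, and the proof of Theorem \ref{t:adv} is complete.

\section{Guards for short refutations}\label{s:guards}

Assume now that every clause of $\Phi$ mentions at least $d$ different holes. Define:
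\begin{itemize}
\item[$\circ$] $\Lambda:=\lceil10\log(LN)\rceil$, and $\kappa$ is the least power of two with $\kappa\ge\Lambda^6$;
\item[$\circ$] $s$ is the largest power of two with $s^{17}\le d$, and $G:=\lceil\log N/\log s\rceil$.
\end{itemize}

\begin{theorem}\label{t:guards}\ \newline
If $d$ is sufficiently big and $\kappa^{50G}\le s$, then $\pi$ has a $(\kappa,s^4)$-guard system.
\end{theorem}

As $d\le N$, the numbers $\Lambda$ and $\kappa$ are large too, and $17\le G\le\log N$. In particular $3(G+1)\le\Lambda$ and $s\ge\kappa^{850}$. We use the parameters
$$w:=s^4,\qquad\rho:=\kappa^{25},\qquad\epsilon:=\frac1{w\kappa^{49}},\qquad z:=s^2\kappa^{49},$$
and, for each {\em scale} $g\in\{0,\dots,G\}$,
$$\tau_g:=s^{17}/\rho^{2g},\qquad\sigma_g:=\tau_gs^g.$$
One should think of scale $g$ as $\tau_g$ holes with $s^g$ atoms in each. All these numbers are powers of two, and
\begin{equation}\label{e:par}\tau_G\ge s^{16},\qquad\sigma_G>2\rho N,\qquad\epsilon z=s^{-2},\qquad\epsilon z^2/\rho=\kappa^{24},\qquad z\le s^{2.1}.\end{equation}

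A measure on atoms is {\em $(g,C)$-spread} if every hole has mass at most $C/\tau_g$ and every atom has mass at most $C/\sigma_g$. A set of atoms is {\em $(g,\delta)$-small} if it is contained in the union of at most $\delta\tau_g$ holes and at most $\delta\sigma_g$ further atoms. A $(g,\delta)$-small set has mass at most $2C\delta$ under a $(g,C)$-spread measure. A $(g+1,\delta)$-small set is $(g,\delta s)$-small.

\subsection{Patterns and covers}\label{s:patterns}

A {\em pattern} in a line $D$ is a probability measure on terms of $D$ of one of the following four kinds. In the second and third kind the two atoms of a term are ordered.
\begin{itemize}
\item[$\circ$] An {\em axiom pattern} is uniform on $\tau_0$ terms $x_e$ in distinct holes. It is $(0,1)$-spread.
\item[$\circ$] An {\em $(a,b)$-matching pattern} is a measure on terms $x_e\wedge x_{e'}$ under which $e$ is $(a,1)$-spread and $e'$ is $(b,1)$-spread.
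\item[$\circ$] An {\em $(a,b)$-star pattern} has $\sigma_a/\rho$ distinct {\em centers} $e$, at most $s^a$ in each hole. Each center has $\epsilon\sigma_b$ {\em leaves} $e'$, at most $s^b$ in each hole, such that $x_e\wedge x_{e'}\in D$. The measure is uniform on these pairs, and $e'$ must be $(b,2\rho)$-spread.
\item[$\circ$] An {\em $a$-mixed pattern} is uniform on $\sigma_a/\rho$ terms $x_e\wedge\neg x_{e'}$ with distinct {\em centers} $e$, at most $s^a$ in each hole. For every hole, $e'$ lies in it with probability at most $1/\kappa$.
\end{itemize}
In the last two kinds the center is $(a,\rho)$-spread. Since $\sigma_G>2\rho N$, no probability measure on atoms is $(G,2\rho)$-spread. So {\em all scales occurring in patterns are less than $G$}. This is what ends the chain of guards relying on other guards.

Call $D$ {\em wide} if it has a pattern, and fix one. The clauses of $\Phi$ are wide. Call $D$ {\em trivial} if it is not wide and has $\kappa$ terms $\neg x_e\wedge\neg x_{e'}$ no two of which share a hole. Call all other lines {\em narrow}.

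\begin{lemma}\label{l:narrow} For every narrow line $D$ there are sets of atoms $S_a\subseteq S^+_a$, for $a=0,\dots,G$, and a set $B^0_D$ of at most $\kappa^2$ holes such that, for all scales $a,b$:
\begin{itemize}
\item[1.] $S_a$ is $(a,\Lambda/\rho)$-small and $S_a^+$ is $(a,\Lambda)$-small;
\item[2.] $D$ has no term $x_e\wedge x_{e'}$ with $e\notin S^+_a$ and $e'\notin S^+_b$;
\item[3.] for every $e\notin S_a$, the set $\{e'\notin S_b\mid x_e\wedge x_{e'}\in D\}$ is $(b,\epsilon)$-small;
\item[4.] if $x_e\wedge\neg x_{e'}\in D$ and $e\notin S_a$, then $e'$ lies in a hole of $B^0_D$, and every term of $D$ with two negative literals mentions a hole of $B^0_D$.
\end{itemize}
\end{lemma}

\proof We try to build each kind of pattern and record why the attempt fails.
\smallskip

\noindent {\em Matchings.} For each $(a,b)$, take a measure of maximal total mass, at most 1, which satisfies the spread conditions of an $(a,b)$-matching pattern. Its mass is less than 1, so every ordered term violates one of the conditions when its weight is increased. The holes and atoms whose condition is tight for $e$ form an $(a,1)$-small set, which we put in $S_a^+$. Those tight for $e'$ form a $(b,1)$-small set, which we put in $S^+_b$. This gives Item 2.
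\smallskip

\noindent {\em Stars.} For each $(a,b)$, choose stars one by one. A center is {\em used up} if it has been chosen, or if its hole contains $s^a$ chosen centers. A leaf is {\em used up} if it belongs to at least $\epsilon\sigma_a$ chosen pairs, or if its hole contains the leaves of at least $\epsilon\sigma_as^b$ chosen pairs. In each step we choose a center and $\epsilon\sigma_b$ of its leaves, at most $s^b$ in each hole, none of them used up.

The two counts for leaves never exceed twice their limits. So $\sigma_a/\rho$ steps would produce a star pattern, and the process stops earlier. At that point the used-up centers form an $(a,1/\rho)$-small set, which we put in $S_a$. Fewer than $\epsilon\sigma_a\sigma_b/\rho$ pairs were chosen, so the used-up leaves form a $(b,1/\rho)$-small set, which we put in $S_b$.

Let $e$ be a center that is not used up, and let $k_j$ count its leaves in hole $j$ that are not used up. Then $\sum_j\min\{k_j,s^b\}<\epsilon\sigma_b$. So fewer than $\epsilon\tau_b$ holes have $k_j\ge s^b$, and the other holes contain fewer than $\epsilon\sigma_b$ of these leaves. This gives Item 3.
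\smallskip

\noindent {\em Negative literals.} For each $a$, choose terms $x_e\wedge\neg x_{e'}$ one by one, with distinct centers, at most $s^a$ centers in each hole, and at most $\sigma_a/(\rho\kappa)$ terms having $e'$ in any given hole. The process stops before $\sigma_a/\rho$ steps. The used-up centers form an $(a,1/\rho)$-small set, which we put in $S_a$. At most $\kappa$ holes reach the limit for $e'$, and we put them in $B^0_D$. Finally, add to $B^0_D$ the fewer than $2\kappa$ holes of a maximal hole-disjoint family of terms with two negative literals. This gives Item 4.
\smallskip

Add $S_a$ to $S_a^+$. The set $S_a$ is a union of $2G+3$ sets that are $(a,1/\rho)$-small, and $S^+_a$ contains $2G+2$ further sets that are $(a,1)$-small. This gives Item 1. \qed
\medskip

For the empty line we take all these sets to be empty. For each narrow line and each $a$, fix a set $H_a$ of at most $\Lambda\tau_a$ holes and a set $I_a$ of at most $\Lambda\sigma_a$ atoms, such that every atom of $S^+_a$ lies in a hole of $H_a$ or belongs to $I_a$. For the empty line these are empty as well.

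\subsection{Sampling the guards}

The guards are sampled in three rounds. ``With high probability'' means with probability $1-o(1)$ as $d\to\infty$. We often use the following form of Chernoff's bound. If $K$ is a sum of independent random variables with values in $[0,b]$, then
\begin{equation}\label{e:chernoff}\mathbb{E}K/2-O(b\Lambda)\le K\le2\,\mathbb{E}K+O(b\Lambda)\end{equation}
except with probability $2e^{-\Lambda}$. Note that $e^{-\Lambda}\le(LN)^{-10}$.
\medskip

\noindent {\bf Round 1: types.} Every hole gets a {\em type}, independently and uniformly from the set
$$\{{\sf empty}\}\cup\{{\sf dense}_g,\ {\sf center}_g,\ {\sf leaf}_g\mid0\le g<G\}.$$
There are $T:=3G+1\le\Lambda$ types. An atom has the type of its hole. The types ${\sf center}_g$ and ${\sf leaf}_g$ are called {\em sparse}. A term of a pattern is {\em well typed} if its atoms have the following types:
\begin{center}
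\begin{tabular}{l|l}
axiom pattern & ${\sf dense}_0$\\
$(a,b)$-matching pattern & ${\sf dense}_a$ and ${\sf dense}_b$\\
$(a,b)$-star pattern & ${\sf center}_a$ and ${\sf leaf}_b$\\
$a$-mixed pattern & ${\sf center}_a$ and ${\sf empty}$
\end{tabular}
\end{center}
The two atoms of such a term lie in different holes, so the well typed terms of a pattern have expected mass at least $1/T^2$. Changing the type of hole $j$ changes this mass by at most the mass $c_j$ of the terms mentioning $j$. We have $\sum_jc_j\le2$ and $c_j\le2/\kappa$. By McDiarmid's inequality \cite{McD}, the mass is below $1/(2T^2)$ with probability at most $\exp(-\kappa/(8T^4))$.

A trivial line has a term $\neg x_e\wedge\neg x_{e'}$ inside the empty holes, except with probability $\exp(-\kappa/T^2)$. Such a term is true on every multi-matching avoiding the empty holes.

Fix the types so that none of these failures occurs for any line.
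\medskip

\noindent {\bf Round 2: sparse guards.} Every atom of type ${\sf center}_g$ or ${\sf leaf}_g$ is {\em kept} independently with probability $z/\sigma_g$. These coins are common to all lines. A well typed term of a star pattern {\em survives} if both of its atoms are kept. A well typed term of a mixed pattern {\em survives} if its center is kept and an additional private coin, of success probability $\epsilon z$, succeeds.

The guard of a line with a star or mixed pattern is called {\em sparse}. Its options are the sets of positive atoms of $\kappa^{23}$ surviving terms, chosen arbitrarily. The next lemma shows that there are enough of them with high probability, since $\kappa^{24}/(8T^2)-O(\Lambda^2)\ge\kappa^{23}$.

\begin{lemma}\label{l:survive} Fix a set of well typed terms of a star or mixed pattern, of total mass $\mu$. Except with probability $O(Ne^{-\Lambda})$, the number of its surviving terms is between $\mu\kappa^{24}/4-O(\Lambda^2)$ and $4\mu\kappa^{24}+O(\Lambda^2)$.
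\end{lemma}

\proof In a mixed pattern the terms survive independently. The expected number is $\mu\epsilon z^2/\rho=\mu\kappa^{24}$, and (\ref{e:chernoff}) applies.

In an $(a,b)$-star pattern, centers and leaves of well typed terms have different types, so their coins are different. Toss the coins of the centers first. Let $K$ be the number of terms in the set with a kept center, divided by $\epsilon\sigma_b$. It is a sum of independent variables in $[0,1]$ with mean $\mu z/\rho$, and we apply (\ref{e:chernoff}) to it. Each leaf has at most $2\epsilon\sigma_a$ centers, of which at most $2\epsilon z\le1$ are kept on average. So by (\ref{e:chernoff}) again, we may assume that every leaf has $O(\Lambda)$ kept centers.

Now toss the coins of the leaves. The number of surviving terms is a sum of independent variables in $[0,O(\Lambda)]$ with mean $K\epsilon z$. A last application of (\ref{e:chernoff}) gives the lemma, as $\epsilon z\le1$. \qed
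\medskip

\noindent {\bf Round 3: dense guards.} The guard of a line with an axiom or matching pattern is called {\em dense}. Its options are given by $\kappa^{23}$ independent samples from the pattern, conditioned on being well typed. In one sample, an atom of type ${\sf dense}_g$ is $(g,2T^2)$-spread.
\medskip

\noindent {\bf The sets $X_D$ and $B_D$.} Let $D$ be narrow.
\begin{itemize}
\item[$\circ$] $X_D$ consists of the atoms of type ${\sf dense}_g$ which are in $S_g$, and the atoms of type ${\sf center}_g$ or ${\sf leaf}_g$ which lie in a hole of $H_{g+1}$.
\item[$\circ$] $B_D$ consists of $B^0_D$ and the holes of all kept atoms of type ${\sf center}_g$ or ${\sf leaf}_g$ which belong to $I_{g+1}$.
\end{itemize}
In both items $g$ ranges over $0,\dots,G-1$. So a dense type of scale $g$ uses the covers of scale $g$, and a sparse type of scale $g$ uses those of scale $g+1$. We call this number the {\em index} of the type.

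The expected number of kept atoms in the second item is at most $G\cdot\Lambda\sigma_{g+1}z/\sigma_g\le\Lambda^2zs$. So with high probability, for all narrow $D$,
$$|B_D|\le\kappa zs=\kappa^{50}s^3\le w/\kappa^5.$$

\subsection{Verifying the conditions}

For a narrow line $D$, define a graph $\Gamma_D$. Its vertices are the atoms of type ${\sf dense}_g$ outside $S_g$, and the atoms of type ${\sf center}_g$ or ${\sf leaf}_g$ which are outside $I_{g+1}$ and outside the holes of $H_{g+1}$. Two vertices are adjacent if they share a hole or their conjunction is a term of $D$.

This graph depends only on the types. Every regular atom is a vertex, and conflicting atoms are adjacent. Lemma \ref{l:narrow} has three consequences.
\begin{itemize}
\item[(P1)] A vertex of index $a$ is not in $S_a$. So Item 4 of the lemma gives (G1).
\item[(P2)] Adjacent vertices of sparse types share a hole, by Item 2.
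\item[(P3)] The neighbors of index $b$ of any vertex form a $(b,2\epsilon)$-small set. This follows from Item 3, as $\epsilon\tau_b\ge1$.
\end{itemize}

\noindent {\bf Condition (G2).} Let $Q$ be the set of atoms in one hole, a set $X_D$, or the neighborhood of a vertex of some $\Gamma_D$. The table bounds the probability that a sample of a dense guard meets $Q$. It also bounds the mass of the well typed terms of a star or mixed pattern that have a positive atom in $Q$.
\begin{center}
\begin{tabular}{l|c|c}
$Q$ & dense guard & star or mixed pattern\\ \hline
a hole & $4T^2/\tau_G$ & $4\rho/\tau_G$\\
$X_D$ & $8T^2\Lambda/\rho$ & $4\Lambda/\rho$\\
a neighborhood & $16T^2\epsilon$ & $16\rho s\epsilon$
\end{tabular}
\end{center}
Each entry is the sum of the bounds for the two atoms of a term. For $X_D$ in the last column we use that $H_{g+1}$ has at most $\Lambda\tau_g/\rho^2$ holes. The last row comes from (P3).

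All entries are at most $\kappa^{-24}$. By (\ref{e:chernoff}) for dense guards and Lemma \ref{l:survive} for sparse ones, $Q$ meets $O(\Lambda^2)\le\kappa/2$ options of the guard, except with probability $O(Ne^{-\Lambda})$. There are $O(L^2N)$ pairs of a guard and a set $Q$. So (G2) holds with high probability.
\medskip

\noindent {\bf Condition (G3).} Fix a narrow line $D$ and a set $U$ of $u$ guards, where $1\le u\le2w$. Consider a family of disjoint conflicting pairs inside $\bigcup_{F\in U}A_D(F)$. We bound separately the pairs that contain an atom of a dense type and those that do not.
\smallskip

\noindent {\em Pairs with a dense atom.} Fix Round 2 and list the options of $U$, the sparse guards first. Reveal the dense samples in order. Call a sample {\em bad} if one of its atoms is adjacent in $\Gamma_D$ to an atom of an earlier option. The earlier options have at most $4w\kappa^{23}$ atoms. By the table, given the past, a sample is bad with probability at most $4w\kappa^{23}\cdot16T^2\epsilon\le\kappa^{-23}$. There are at most $u\kappa^{23}$ samples, so there are more than $3u\Lambda$ bad ones with probability at most $e^{-3u\Lambda}$.

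The two atoms of a conflicting pair come from live options. These are two different entries of the list, because the two atoms of a live option do not conflict. If one of the atoms has a dense type, then the later of the two entries is a dense sample, and it is bad. A sample meets at most two of our disjoint pairs. So there are at most $6u\Lambda$ pairs of this kind.
\smallskip

\noindent {\em Pairs of sparse atoms.} By (P2), both atoms of such a pair lie in one hole. For a hole $j$ of a center type, let $K_j$ count the kept atoms in $j$ which are centers of well typed terms in the patterns of $U$. For a hole $j$ of a leaf type, let $K_j$ count the kept atoms in $j$ which are leaves of kept centers in these patterns. The number of pairs is at most $\sum_j\lfloor K_j/2\rfloor$.

For holes of center types, the $K_j$ are independent sums of independent indicators. Their means $\mu_j$ satisfy $\mu_j\le uz/\tau_G$ and $\sum_j\mu_j\le uz$.

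With high probability, every pattern has at most $z$ kept centers. Condition on coins of the centers for which this holds. Then the $K_j$ for holes of leaf types are also independent sums of independent indicators. In an $(a,b)$-star pattern, a center has on average at most $s^bz/\sigma_b\le z/\tau_G$ kept leaves in each hole, and at most $\epsilon z\le1$ in total. So $\mu_j\le uz^2/\tau_G$ and $\sum_j\mu_j\le uz$.

In both cases, (\ref{e:par}) gives $\sum_j\mu_j^2\le u^2z^3/\tau_G\le1$. Since $\Pr[K_j=k]\le\mu_j^k/k!$,
$$\mathbb{E}\,e^{\lfloor K_j/2\rfloor}\le1+\sum_{k\ge2}e^{k/2}\frac{\mu_j^k}{k!}\le1+3\mu_j^2.$$
By Markov's inequality, each of the two parts of $\sum_j\lfloor K_j/2\rfloor$ exceeds $3u\Lambda$ with probability at most $e^{3-3u\Lambda}$.
\smallskip

Altogether there are at most $12u\Lambda\le\kappa u$ pairs, except with probability $O(e^{-3u\Lambda})$. There are at most $L^{u+1}$ choices of $D$ and $U$ for each $u$. So (G3) holds with high probability, and the proof of Theorem \ref{t:guards} is complete.

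\subsection{The lower bound}

\begin{theorem}\label{t:main}\ \newline
There is $c>0$ such that the following holds. Let $\Phi$ be a set of clauses in the variables $x_{i,j}$, $i\in[m]$, $j\in[n]$, without negative literals, each mentioning at least $d\ge2$ different holes. If $\Phi$ together with the hole axioms has a $\Res(2)$-refutation with $L$ lines, then
$$\log(Lmn)\ge c\cdot d^{\,c\log d/\log(mn)}.$$
\end{theorem}

\proof We have $d\le N$. By making $c$ small we may therefore assume that $d$ is sufficiently big. Suppose $\kappa^{50G}\le s$. Then Theorem \ref{t:guards} gives a $(\kappa,s^4)$-guard system. Its parameters satisfy the assumptions of Theorem \ref{t:adv}, which is a contradiction.

Hence $\Lambda^7\ge\kappa>s^{1/(50G)}$. Using $G\le2\log N/\log s$ and $\log s\ge(\log d)/18$, we get
$$\log\Lambda\ge\frac{\log^2s}{700\log N}=\Omega\left(\frac{\log^2d}{\log N}\right).$$
Since $\Lambda=\lceil10\log(LN)\rceil$, the theorem follows. \qed
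\medskip

For $\neg\PHP^m_n$ with $m\le n^C$ we have $d=n$ and $mn\le n^{2C}$. Theorem \ref{t:main} gives $\log L\ge c\,n^{c/(2C)}-2C\log n$, which proves Theorem \ref{t:inf}.

\section*{AI disclosure} The results and the text of this paper were produced by an AI system. The proofs have not been refereed or machine-checked.

\end{document}
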